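\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem*{corintro}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarkintro}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathfrak X}
\newcommand{\GL}{\mathsf{GL}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sr}{sr}

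\begin{document}

\title{Holomorphic Fricke coordinates on Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Uniformization embeds the Teichm\"uller space of a closed surface in a character variety, equivariantly for the mapping class group but not holomorphically. We consider the problem of finding equivariant maps which are holomorphic. This is the analogue for flat connections of Franchetta's problem on line bundles over the universal curve.

We prove that, in every genus $g\geq 2$, Teichm\"uller space has an equivariant injective holomorphic immersion into a character variety. Hence finitely many holomorphic functions separate its points and tangent vectors, and are transformed polynomially by all mapping classes.

The flat connections we use are attached to tensors in the Hodge bundles of finite covers. Enough of these tensors exist over the whole moduli space because of a positivity property derived from Kazhdan's theorem on Bergman kernels. Injectivity comes from the growth of the monodromy, which detects extremal lengths. We also show that for $g\geq 3$ an equivariant holomorphic map cannot take all its values among Anosov representations.
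\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The classical coordinates on Teichm\"uller space are of two kinds. Those of Fricke and Klein are traces of the uniformizing representation. Mapping classes act on them by polynomial substitutions, but they are only real analytic. Those of Bers are holomorphic, but they depend on a base point and give no algebraic description of the action. The purpose of this article is to show that both properties can be had at once, if representations of higher rank are allowed.

Let $S$ be a closed oriented surface of genus $g\geq 2$, with fundamental group $\pi$, mapping class group $\Mod$ and Teichm\"uller space $\T$. For a complex reductive group $G$, the character variety $\X(G)=\Hom(\pi,G)/\!\!/G$ is an affine variety on which $\Mod$ acts algebraically. We ask whether there is a non-constant equivariant holomorphic map $\T\to\X(G)$. In other words, can one attach a flat bundle to every Riemann surface of genus $g$, naturally and holomorphically, so that the monodromy varies?

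The constant maps correspond to representations fixed by $\Mod$, for which we refer to Landesman--Litt \cite{LL}. For $g\geq 3$, the known results suggest that there are no others. By the strong Franchetta theorem \cite{Mes}, the only algebraic choice of a line bundle of degree zero on every curve is the trivial one. In rank two, one would try the holonomies of a holomorphic family of projective structures. By an observation of Zhao, reproved in \cite[\S1.2]{EFW}, no such family exists over a complete curve in the moduli space. Period maps are equivariant and holomorphic, but their targets are flag varieties, on which $\Mod$ acts through a linear representation. We have not found the question in print in the above generality, and we know of no earlier non-constant example in genus $g\geq 3$.

Our main result gives a map which even determines the marked Riemann surface.

\begin{theoremintro}\label{thm:A}
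For every $g\geq 2$ there are a product $G$ of general linear groups and a $\Mod$-equivariant holomorphic map $F\colon\T\to\X(G)$ with the following properties.
\begin{itemize}
\item[] \textbf{Injectivity:} $F$ is injective.
\item[] \textbf{Immersion:} the pullbacks by $F$ of the differentials of regular functions on $\X(G)$ span every cotangent space of $\T$.
\item[] \textbf{Algebraicity:} each component of $F$ is the monodromy of an algebraic vector bundle with an algebraic relative connection on the universal curve over the stack $\mathcal M_g$.
\end{itemize}
For some $r$, there is also an injective equivariant holomorphic map $\T\to\X(\GL_r)$.
\end{theoremintro}

\begin{corintro}
There are holomorphic functions $z_1,\ldots,z_k$ on $\T$ which define an injective immersion $\T\to\C^k$, and such that $z_i\circ\psi\in\Q[z_1,\ldots,z_k]$ for all $i$ and all $\psi\in\Mod$.
\end{corintro}

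\begin{remarkintro}
We do not claim that $F$ is proper, or a homeomorphism onto its image, and the proof gives no bound on the rank. If one only wants a non-constant map, there is an explicit example of rank $4(2^g-1)$, given in \S\ref{subsec:example}.
\end{remarkintro}

The proof of Theorem \ref{thm:A} is completed in Section \ref{sec:proof}. We now describe its two ingredients, and then some constraints on maps of this kind.

\subsection{The construction}

\subsubsection*{Cyclic connections}
Let $Y$ be a compact Riemann surface and $s\in H^0(Y,K_Y)^{\otimes n}$. In Section \ref{sec:cyclic} we attach to $s$, without any choices, a holomorphic connection on a trivial bundle over $Y$. It is obtained by truncating the tautological connection of Chen's theory of iterated integrals \cite{Chen} and closing it up by means of $s$, in the manner of a cyclic Higgs bundle \cite{Bar}. When $s$ is large, the growth of the monodromy is governed by the image $\sigma(s)\in H^0(Y,K_Y^n)$ of $s$ under multiplication, which we call the \emph{symbol}. This is an elementary case of the WKB method, cf.\ \cite{KNPS}. If the symbol is a power of a Jenkins--Strebel differential, the growth rate computes an extremal length. For the local study of the monodromy of connections on trivial bundles over a varying curve, see Calsamiglia--Deroin--Heu--Loray \cite{CDHL}.

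\subsubsection*{Positivity on finite covers}
We thus need tensors which are defined over the whole moduli space and have a prescribed symbol at a given point. Scalar modular forms provide global tensors, through the inclusion of the determinant of the Hodge bundle in a tensor power, but their symbols vanish. In Section \ref{sec:positivity} we show that every symbol of a suitable degree can be reached once the curves are replaced by sufficiently deep unramified covers (Theorem \ref{thm:interpolation}). The reason is that the tautological bundle on the projectivized Hodge bundle of the covers is strictly positive along the canonical curve. We deduce this from Kazhdan's theorem on the convergence of Bergman kernels. The passage from pointwise positivity to global sections is in the spirit of Brunebarbe--Klingler--Totaro \cite{BKT}.

\subsection{Constraints}
The representations in Theorem \ref{thm:A} are far from the Fuchsian ones, and the underlying bundles carry flat unitary connections with constant, finite monodromy. The next statement, proven in Section \ref{sec:constraints}, partly accounts for these features. Its second part follows quickly from the holomorphic connection on the second Chern intersection bundle constructed by Eriksson--Freixas i Montplet--Wentworth \cite{EFW}.

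\begin{theoremintro}\label{thm:B}
\begin{enumerate}
\item Let $g\geq 3$. No equivariant holomorphic map $\T\to\X(\GL_r)$ takes all its values among projective Anosov representations.
\item Let $\mathcal E$ be a holomorphic vector bundle of rank $r\geq 2$, with a holomorphic relative connection, on a non-isotrivial family of smooth curves of genus $g$ over a compact Riemann surface. Then $\mathcal E$ is not a family of opers. If its restriction to one fiber is stable, then $\mathcal E$ has a projectively flat unitary connection on the total space.
\end{enumerate}
\end{theoremintro}

\subsection{Notation and conventions}
Points of $\X(\GL_r)$ are identified with semisimple representations, or with their characters. By Procesi \cite{Pro}, the coordinate ring of $\X(\GL_r)$ is generated over $\Q$ by finitely many functions $\rho\mapsto\tr\rho(\gamma)$. A map to $\X(\GL_r)$ is therefore holomorphic if all its traces are. We compose loops so that parallel transport is a homomorphism. The spectral radius of an endomorphism $A$ is denoted by $\sr(A)$. Projective bundles parametrize one-dimensional quotients, and tensor products of line bundles on them are written additively.

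\section{Cyclic connections}\label{sec:cyclic}

In this section $Y$ is a compact Riemann surface of genus at least $2$, and $H=H^0(Y,K_Y)$. We define the connection attached to a tensor and study its monodromy, first for small tensors and then for large ones.

\subsection{Definition}
Let $n\geq 2$ and $s\in H^{\otimes n}$, seen as a linear form on $(H^\vee)^{\otimes n}$. Set
\[
W=\bigoplus_{j=0}^{n-1}W_j,\qquad W_j=(H^\vee)^{\otimes j},\qquad W_0=\C.
\]
For $a\in H^\vee$, define $\varphi_s(a)\in\End W$ by
\[
\varphi_s(a)w=
\begin{cases}
a\otimes w\in W_{j+1}&\text{if } w\in W_j,\ j<n-1,\\
s(a\otimes w)\in W_0&\text{if } w\in W_{n-1}.
\end{cases}
\]
This is linear in $a$. Hence $\varphi_s\in\End W\otimes H$ is a matrix of holomorphic $1$-forms. The \emph{cyclic connection} of $s$ is the connection $d-\varphi_s$ on the trivial bundle $Y\times W$. We denote its monodromy representation by $\rho_s$. The construction commutes with isomorphisms of Riemann surfaces, and depends holomorphically on $(Y,s)$.

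\begin{lemma}\label{lemma:spectrum}
\begin{enumerate}
\item For $t\in\C^\times$, the form $\varphi_{t^ns}$ is conjugate to $t\varphi_s$ by a constant matrix.
\item For a tangent vector $v$ of $Y$, the characteristic polynomial of $\varphi_s(v)$ is
\[
z^{\dim W-n}\bigl(z^n-\sigma(s)(v)\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For the first point, conjugate $t\varphi_s$ by the operator equal to $t^{-j}$ on $W_j$. For the second, $\varphi_s(a)$ has degree one for the $\Z/n$-grading of $W$. Therefore $\tr\varphi_s(a)^k=0$ unless $n$ divides $k$. By cyclicity of the trace, for $j\geq 1$,
\begin{equation}\label{eq:trace}
\tr\varphi_s(a)^{jn}=n\tr\bigl(\varphi_s(a)^{jn}|_{W_0}\bigr)=n\,s(a,\ldots,a)^j.
\end{equation}
If $a$ is evaluation on $v$, then $s(a,\ldots,a)=\sigma(s)(v)$, and these traces are the power sums of the roots of the stated polynomial.
\end{proof}

\subsection{Small tensors}

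\begin{lemma}\label{lemma:small}
For $\gamma\in\pi_1(Y)$, there is a linear form $c_\gamma$ on $H^{\otimes n}$ such that
\[
\tr\rho_s(\gamma)=\dim W+c_\gamma(s)+O(\|s\|^2).
\]
If $\sigma(s)\neq 0$, then $c_\gamma(s)\neq 0$ for some $\gamma$.
\end{lemma}

\begin{proof}
The parallel transport along $\gamma$ is the sum, over $k\geq 0$, of the $k$-fold iterated integrals of $\varphi_s$. By the grading, the trace of such a term vanishes unless $k=jn$, and it is then homogeneous of degree $j$ in $s$. This gives the expansion, with $c_\gamma(s)$ the trace of the $n$-fold iterated integral.

Let $p_\gamma\in H^\vee$ be the period of $\gamma$. Split an iterated integral along $\gamma^k$ according to the $k$ copies of $\gamma$. Together with \eqref{eq:trace}, this gives
\[
c_{\gamma^k}(s)=\binom{k}{n}\,n\,s(p_\gamma,\ldots,p_\gamma)+O(k^{n-1}),\qquad k\to\infty.
\]
If $\sigma(s)\neq 0$, the polynomial $a\mapsto s(a,\ldots,a)$ is not zero. It does not vanish on the whole period lattice, which is Zariski dense in $H^\vee$. The claim follows.
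\end{proof}

\subsection{Large tensors}
We recall two standard estimates, with proofs.

\begin{lemma}\label{lemma:ODE}
Let $A\colon\R/\ell\Z\to\End W$ be smooth. For $t>0$, let $T(t)$ be the monodromy of the equation $\dot w=tA(u)w$.
\begin{enumerate}
\item We have $\displaystyle\limsup_{t\to\infty}t^{-1}\log\sr(T(t))\leq\int_0^\ell\sr(A(u))\,du$.
\item Suppose that, for every $u$, the number $1$ is a simple eigenvalue of $A(u)$ and the other eigenvalues have real part less than $1$. Then $\displaystyle\liminf_{t\to\infty}t^{-1}\log\sr(T(t))\geq\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varepsilon>0$. Every point of $[0,\ell]$ has a neighborhood on which $\|A(u)\|\leq\sr(A(u))+\varepsilon$, for a suitable fixed norm on $W$. Divide $[0,\ell]$ into finitely many such intervals and apply Gronwall's inequality on each. The changes of norm contribute a factor independent of $t$. This proves (1).

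For (2), write $W=W'(u)\oplus W''(u)$, where $W'(u)$ is the eigenline for $1$ and $W''(u)$ is the sum of the other generalized eigenspaces. This splitting is smooth and periodic. Choose $\delta>0$ such that the eigenvalues on every $W''(u)$ have real part less than $1-\delta$. Fix a hermitian norm $|\cdot|$ on $W$. The formula
\[
h_u(w,w)=\int_0^\infty\bigl|e^{x(A(u)-1+\delta)}w\bigr|^2dx
\]
defines a smooth periodic hermitian metric on $W''$, and $\operatorname{Re}h_u(A(u)w,w)\leq(1-\delta)h_u(w,w)$.

For a solution $w=w'+w''$, put $\alpha=|w'|^2$ and $\beta=h_u(w'',w'')$. There is a constant $C$, independent of $t$, such that
\[
\dot\alpha\geq 2t\alpha-C(\alpha+\beta),\qquad \dot\beta\leq 2t(1-\delta)\beta+C(\alpha+\beta).
\]
If $t\delta>2C$, then $\dot\alpha>\dot\beta$ wherever $\alpha=\beta>0$. The condition $\beta\leq\alpha$ is thus preserved, and under it $\dot\alpha\geq 2(t-C)\alpha$. Following such a solution for $k$ periods, we find $\|T(t)^k\|\geq c\,e^{k(t-C)\ell}$, with $c>0$ independent of $k$. Hence $\sr(T(t))\geq e^{(t-C)\ell}$.
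\end{proof}

Let $\gamma$ be an essential simple closed curve on $Y$. Its extremal length $\Ext_Y(\gamma)$ is the supremum, over conformal metrics of area one, of the squared length of the free homotopy class. By the theorem of Jenkins and Strebel \cite{Str}, there is a holomorphic quadratic differential $q_\gamma$ of area one whose regular horizontal trajectories are closed, homotopic to $\gamma$, and of length $\Ext_Y(\gamma)^{1/2}$.

\begin{proposition}\label{prop:growth}
Let $n$ be even and $\sigma(s)=q^{n/2}$, where $q$ is a holomorphic quadratic differential of area at most one. Then
\[
\limsup_{t\to\infty}t^{-1}\log\sr\bigl(\rho_{t^ns}(\gamma)\bigr)\leq\Ext_Y(\gamma)^{1/2}.
\]
If $q=q_\gamma$, the limit exists and equality holds.
\end{proposition}

\begin{proof}
By Lemma \ref{lemma:spectrum}, we may replace $\varphi_{t^ns}$ by $t\varphi_s$, and $\sr(\varphi_s(v))=|q(v)|^{1/2}$. Apply Lemma \ref{lemma:ODE} (1) along the smooth representatives of $\gamma$. The left hand side is then at most the length of the class of $\gamma$ in the metric $|q|^{1/2}$, which gives the inequality.

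If $q=q_\gamma$, take a closed horizontal trajectory, parametrized by arc length. Along it, the non-zero eigenvalues of $\varphi_s$ are the $n$-th roots of unity, and each is simple. Lemma \ref{lemma:ODE} (2) gives the opposite inequality.
\end{proof}

\subsection{Example: a family attached to a modular form}\label{subsec:example}
This subsection is not used in the sequel. Let $g\geq 3$, and let $H$ be the Hodge bundle on $\T$. The theta series of the lattice $E_8$ is a Siegel modular form of weight $4$, and gives an invariant section $f$ of $(\det H)^4$. It is not identically zero, since the closure of the Jacobian locus contains the products of elliptic curves. It has zeros, since $\det H$ has positive degree on complete curves in the moduli space. Consider the bundle
\[
W=\bigoplus_{j=0}^{3}\ \bigoplus_{i=0}^{g-1}\ \textstyle\bigwedge^iH^\vee\otimes(\det H)^{-j},
\]
of rank $4(2^g-1)$. Let $\varphi(a)$ be exterior multiplication by $a\in H^\vee$, where we identify $\bigwedge^gH^\vee$ with $(\det H)^{-1}$ and map $(\det H)^{-4}$ to the trivial summand by $f$. The monodromy of $d-\varphi$ is an equivariant holomorphic map on $\T$.

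Where $f$ vanishes, the $\varphi(a)$ are simultaneously strictly triangular, so the monodromy is unipotent. Conversely, suppose that the monodromy is unipotent. A flat subbundle of a trivial bundle has degree zero, hence is constant. Moreover, a rank one connection $d-\omega$ has trivial monodromy only if $\omega=0$. Thus the $\varphi(a)$ are simultaneously strictly triangular, and this forces $f$ to vanish at the point. The map is therefore not constant.

\section{Hodge bundles of finite covers}\label{sec:positivity}

In this section we construct global tensors with prescribed symbols. We first fix notation for families of covers. We then prove a pointwise positivity property, and convert it into an interpolation theorem.

\subsection{Families of covers}\label{subsec:covers}
Let $N\subset\pi$ be a characteristic subgroup of finite index, and let $S_N\to S$ be the corresponding cover, of genus $h$ and with deck group $D=\pi/N$. The lifts of mapping classes form a subgroup $\Lambda$ of the mapping class group of $S_N$, with an exact sequence
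\[
1\to D\to\Lambda\to\Mod\to 1.
\]
Lifting complex structures gives an injective, holomorphic, $\Lambda$-equivariant map $X\mapsto Y_X$ from $\T$ to the Teichm\"uller space of $S_N$. Each $\lambda\in\Lambda$ induces isomorphisms $Y_X\to Y_{\lambda X}$. In particular, the stabilizer $\Lambda_X$ of $X$ acts faithfully on $Y_X$.

Let $\Lambda'\subset\Lambda$ be the kernel of the action on $H_1(S_N,\Z/3)$, and let $d$ be its index. The group $\Lambda'$ is torsion free, so it acts freely on $\T$. The quotient $M=\T/\Lambda'$ is a smooth quasi-projective variety, finite and \'etale over the stack $\mathcal M_g$. The curves $Y_X$ form an algebraic family $\mathcal Y\to M$, finite and \'etale over the universal curve of genus $g$.

Let $H$ be the Hodge bundle of $\mathcal Y\to M$, with its $L^2$ metric. Put $P=\mathbb P(H)$, and endow $L=\mathcal O_P(1)$ with the induced metric. Evaluation of $1$-forms at points defines the canonical map $j\colon\mathcal Y\to P$, with $j^*L=K_{\mathcal Y/M}$. We view $\Sym^nH$ inside $H^{\otimes n}$ as the symmetric tensors. A section $s$ of $nL$ is then a section of $H^{\otimes n}$, and its symbol is $j^*s$.

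If $|D|>4$, then $j$ is an embedding on every fiber. Indeed, if $Y_X$ were hyperelliptic, $D$ would act freely on its $2h+2$ Weierstrass points. Since $|D|$ also divides $2h-2$, it would divide $4$.

\subsection{Curvature along the canonical curve}
We identify $T_X\T$ with the space of harmonic Beltrami differentials on $X$, and pull these back to $Y_X$. By Griffiths' formula \cite{Gri}, the curvature of $H$ in the direction $\mu$, evaluated on a form $\omega$, is a positive multiple of the squared norm of the functional
\[
\theta_\mu(\omega)\colon\omega'\longmapsto\int_{Y_X}\mu\,\omega\,\omega'.
\]
At the point of $P$ given by the quotient $\langle\,\cdot\,,\omega\rangle$, with $\|\omega\|=1$, the form $c_1(L)$ is the sum of this horizontal term and of the Fubini--Study form of the fiber. Thus $c_1(L)$ is semipositive. It is positive definite at this point if and only if $\mu\mapsto\theta_\mu(\omega)$ is injective. At the point $j(y)$, the form $\omega$ is proportional to the Bergman kernel of $Y_X$ at $y$.

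\begin{proposition}\label{prop:positive}
Let $X\in\T$. There is a characteristic subgroup $N\subset\pi$, of finite index greater than $4$, such that $c_1(L)$ is positive definite on the tangent space of $P$ at every point of $j(Y_X)$.
\end{proposition}

\begin{proof}
Write $X=\pi\backslash\D$, where $\D$ is the unit disk. Choose a decreasing sequence of characteristic subgroups $N_k$ of finite index, with trivial intersection. Put $Y_k=N_k\backslash\D$. Lift an orthonormal basis $f_i(z)\,dz$ of holomorphic $1$-forms on $Y_k$, for the norm $(\int|f|^2dA)^{1/2}$, and set
\[
B_k(z,w)=\sum_if_i(z)\overline{f_i(w)},\qquad B(z,w)=\frac{1}{\uppercase{\pi}(1-z\overline w)^2}.
\]
Here $B$ is the Bergman kernel of the disk, and $\pi$ in its denominator is the usual constant.

\medskip
\noindent\emph{Step 1: $B_k\to B$ locally uniformly.} This is Kazhdan's theorem, see \cite[Appendix]{McM}. We recall the argument. Every relatively compact disk in $\D$ embeds in $Y_k$ for large $k$. The extremal property of Bergman kernels then shows that the $B_k$ are locally uniformly bounded, and that any subsequential limit $B'$ satisfies $B'(w,w)\leq B(w,w)$. The integral of $B_k(w,w)\,dA$ over $X$ is the genus of $Y_k$ divided by $[\pi:N_k]$. It tends to $g-1$, which is the integral of $B(w,w)\,dA$ over $X$. Hence $B'=B$ on the diagonal. Both functions are holomorphic in $(z,\overline w)$, so they agree everywhere.

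\medskip
\noindent\emph{Step 2: convergence in $L^2$.} The Dirichlet domains $\Omega_k$ of $N_k$ centered at $0$ exhaust $\D$. If $w_k\to w$ in $\D$, then $\mathbf 1_{\Omega_k}B_k(\cdot,w_k)$ converges to $B(\cdot,w)$ locally uniformly. The squared $L^2$ norms are $B_k(w_k,w_k)$, and they converge to $B(w,w)=\|B(\cdot,w)\|^2$. Therefore the convergence holds in $L^2(\D)$.

\medskip
\noindent\emph{Step 3: conclusion.} Suppose that positivity fails for infinitely many $k$. For these, there are a harmonic Beltrami differential $\mu_k$ on $X$, of norm one, and a point $w_k\in\D$, such that
\[
\int_{\Omega_k}\mu_k(z)B_k(z,w_k)B_k(z,w')\,dA(z)=0\qquad\text{for all }w'\in\D.
\]
Using the deck group, we may take $w_k$ in a fixed compact fundamental domain of $X$. After passing to a subsequence, $w_k\to w$, and $\mu_k\to\mu\neq 0$ uniformly. By Step 2,
\[
\int_\D\mu(z)B(z,w)B(z,w')\,dA(z)=0\qquad\text{for all }w'\in\D.
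\]
This condition is invariant under automorphisms of the disk, so we may assume that $w=0$. Then $B(\cdot,w)$ is constant, and expanding in $\overline{w'}$ gives $\int_\D\mu z^i\,dA=0$ for all $i\geq 0$. Now $\mu$ is bounded and has the form $(1-|z|^2)^2\overline\psi$, with $\psi$ holomorphic. Integration in polar coordinates shows that all Taylor coefficients of $\psi$ vanish. This contradicts $\mu\neq 0$.
\end{proof}

\subsection{Interpolation of symbols}
Choose a smooth projective compactification $\overline M$ of $M$ whose boundary has simple normal crossings. The local monodromies on the cohomology of $\mathcal Y\to M$ are quasi-unipotent and trivial modulo $3$, hence unipotent. Let $\overline H$ be the canonical extension of $H$. Let $p\colon\overline P\to\overline M$ be its projective bundle, whose tautological bundle we still denote by $L$. We use three known facts.

\begin{enumerate}
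\item[(P1)] The bundle $L$ is nef, by the Fujita--Kawamata theorem \cite{Kaw}. By the nilpotent orbit theorem \cite{Sch}, the $L^2$ metric is locally bounded below by a positive constant in frames of $\overline H$.
\item[(P2)] Let a line bundle on a smooth projective variety of dimension $e$ have a singular metric with semipositive curvature current $\Theta$. Then its volume is at least $\int\Theta_{\mathrm{ac}}^e$, where $\Theta_{\mathrm{ac}}$ is the absolutely continuous part (Boucksom \cite{Bou}).
\item[(P3)] Let $L$ be nef and big. The union $\Null(L)$ of the positive dimensional subvarieties $Z$ with $L^{\dim Z}\cdot Z=0$ is Zariski closed. For $A$ ample and $k$ large, it is the stable base locus of $kL-A$ (Nakamaye \cite{Nak}; see \cite[Theorem 10.3.5]{Laz}).
\end{enumerate}

\begin{lemma}\label{lemma:null}
If $c_1(L)$ is positive definite at $x\in P$, then $L$ is big and $x\notin\Null(L)$.
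\end{lemma}

\begin{proof}
The local weights of the metric on $L$ are the logarithms of the norms of local frames of $L^\vee\subset p^*\overline H^\vee$. They are plurisubharmonic on $P$. By (P1) they are locally bounded above on $\overline P$, so they extend to plurisubharmonic functions.

Let $Z$ be an irreducible subvariety of dimension $e\geq 1$ containing $x$. Since $Z$ meets $P$, the singular metric can be pulled back to a resolution of $Z$. Its curvature is smooth and positive definite on a non-empty open set. By (P2), the pullback of $L$ has positive volume. This volume equals $L^e\cdot Z$, because $L$ is nef. The case $Z=\overline P$ shows that $L$ is big.
\end{proof}

\begin{theorem}\label{thm:interpolation}
Let $X_0\in\T$. There are a characteristic subgroup $N\subset\pi$ of finite index, a Zariski open set $M^\circ\subset M$ containing the image of $X_0$, an even integer $n\geq 44$, and a finite dimensional space $U$ of algebraic sections of $H^{\otimes n}$ on $M$, with the following properties. Let $m\in M^\circ$, let $q\in H^0(Y_m,K^n)$, and let $\Sigma\subset M\setminus\{m\}$ have at most $2d$ points.
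\begin{enumerate}
\item There is $s\in U$ which vanishes on $\Sigma$ and satisfies $\sigma(s(m))=q$.
\item For every $\xi\in T_m^*M$, there is $s\in U$ which vanishes to second order on $\Sigma$ and satisfies $s(m)=0$ and $ds(m)=\xi\otimes s_0$, where $\sigma(s_0)=q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $N$ from Proposition \ref{prop:positive}, applied to $X_0$, and define
\[
M^\circ=\{m\in M:\ j(Y_m)\cap\Null(L)=\emptyset\}.
\]
This set is Zariski open, because $\mathcal Y\to M$ is proper. It contains the image of $X_0$ by Lemma \ref{lemma:null}.

Let $A_0$ be a very ample line bundle on $\overline M$ whose sections separate any $2d+1$ points. Let $A_1$ be very ample on $\overline P$. By (P3), there are positive integers $k$ and $b$ such that the base locus of $b(kL-A_1-p^*A_0)$ is $\Null(L)$. Set $n_0=bk$, and replace $A_0,A_1$ by $bA_0,bA_1$. Then
\[
L'=n_0L-p^*A_0
\]
is the sum of a very ample bundle and of a bundle generated by its sections outside $\Null(L)$. Hence, for $m\in M^\circ$, the sections of $L'$ embed $j(Y_m)\simeq Y_m$ in a projective space. The degree $\delta=n_0(2h-2)$ of the image is independent of $m$.

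On a smooth connected projective curve of degree $\delta$, the hypersurfaces of degree $e\geq\delta$ cut out a complete linear system \cite{GLP}. Fix an even integer $e\geq\max(\delta,44)$. Then the restriction map
\begin{equation}\label{eq:restriction}
H^0(\overline P,eL')\longrightarrow H^0(j(Y_m),eL')
\end{equation}
is surjective for every $m\in M^\circ$. We put $n=en_0$ and $U=H^0(\overline P,nL)$.

Choose a section $f$ of $A_0$ which vanishes on $\Sigma$ but not at $m$. By \eqref{eq:restriction}, there is $u\in H^0(\overline P,eL')$ such that $f^eu\in U$ restricts to $q$ on $j(Y_m)$. The section $s=f^eu$ proves (1). For (2), choose a section $f_1$ of $A_0$ such that $f_1/f$ vanishes at $m$ with differential $\xi$, and take $s=f_1f^{e-1}u$.
\end{proof}

\section{Equivariant maps to character varieties}\label{sec:proof}

We now combine the two previous sections. The tensors of Theorem \ref{thm:interpolation} give a finite dimensional family of equivariant maps. We show that such families separate points and tangent vectors, and conclude by a general position argument.

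\subsection{The map attached to a tensor}\label{subsec:map}
Keep the notation of \S\ref{subsec:covers}. An algebraic section $s$ of $H^{\otimes n}$ on $M$ lifts to a $\Lambda'$-invariant section on $\T$. For $\lambda\in\Lambda$, let $\lambda s$ be its translate. Thus $(\lambda s)(X)$ is the image of $s(\lambda^{-1}X)$ under the isomorphism $Y_{\lambda^{-1}X}\to Y_X$. We define representations of $N$ and of $\pi$ by
\[
R_s(X)=\bigoplus_{\lambda\in\Lambda/\Lambda'}\rho_{(\lambda s)(X)},\qquad F_s(X)=\Ind_N^\pi R_s(X).
\]
Cyclic connections commute with isomorphisms, so $R_s$ is $\Lambda$-equivariant. Since $D$ acts trivially on $\T$, the character of $R_s(X)$ is invariant under conjugation by $\pi$. Consequently,
\begin{equation}\label{eq:character}
\tr F_s(X)(\gamma)=
\begin{cases}
|D|\,\tr R_s(X)(\gamma)&\text{if }\gamma\in N,\\
0&\text{if }\gamma\notin N.
\end{cases}
\end{equation}
This formula shows that $F_s$ is a $\Mod$-equivariant map from $\T$ to a character variety. For $s$ in a finite dimensional space, it is holomorphic in $(s,X)$.

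The cyclic connections of $s$ form an algebraic bundle with an algebraic relative connection on $\mathcal Y\to M$. Take its direct image under the finite \'etale map from $\mathcal Y$ to the universal curve over $\mathcal M_g$. The sum of $|D|$ copies of this direct image has monodromy $F_s$.

\subsection{Separation of points and tangent vectors}

\begin{proposition}\label{prop:separation}
Let $N$, $M^\circ$, $n$ and $U$ be as in Theorem \ref{thm:interpolation}. Let $X\in\T$ have a translate under $\Mod$ whose image in $M$ lies in $M^\circ$.
\begin{enumerate}
\item For every $X'\neq X$ in $\T$, there is $s\in U$ with $F_s(X)\neq F_s(X')$.
\item For every non-zero $v\in T_X\T$, there are $s\in U$ and $\gamma\in\pi$ with $\partial_v\tr F_s(\gamma)\neq 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By equivariance, we may assume that the image $m$ of $X$ lies in $M^\circ$. By \eqref{eq:character}, it is enough to prove both statements for $R_s$.

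\medskip
\noindent\emph{Step 1: points.} The marked surfaces $Y_X$ and $Y_{X'}$ are distinct. By Kerckhoff's formula \cite{Ker}, their Teichm\"uller distance is half the logarithm of the supremum of $\Ext_{Y_X}(\gamma)/\Ext_{Y_{X'}}(\gamma)$ over essential simple closed curves $\gamma$ on $S_N$. We can therefore choose $\gamma$ with
\[
\Ext_{Y_{X'}}(\gamma)<\Ext_{Y_X}(\gamma).
\]
Let $\Sigma$ be the image in $M$ of the orbits of $X$ and $X'$, with $m$ removed. It has at most $2d$ points. By Theorem \ref{thm:interpolation} (1), there is $s\in U$ which vanishes on $\Sigma$ and has $\sigma(s(X))=q_\gamma^{n/2}$. Here $q_\gamma$ is the Jenkins--Strebel differential of $\gamma$ on $Y_X$.

The representation $R_{t^ns}(X)$ has $\rho_{t^ns(X)}$ as a summand. By Proposition \ref{prop:growth},
\[
\liminf_{t\to\infty}t^{-1}\log\sr\bigl(R_{t^ns}(X)(\gamma)\bigr)\geq\Ext_{Y_X}(\gamma)^{1/2}.
\]
On the other hand, the image of $\lambda^{-1}X'$ in $M$ either belongs to $\Sigma$ or equals $m$. Thus each tensor $(\lambda s)(X')$ is either zero or the image of $s(X)$ under some isomorphism $Y_X\to Y_{X'}$. In both cases its symbol is the $n/2$-th power of a quadratic differential of area at most one on $Y_{X'}$. Applying Proposition \ref{prop:growth} to every summand gives
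\[
\limsup_{t\to\infty}t^{-1}\log\sr\bigl(R_{t^ns}(X')(\gamma)\bigr)\leq\Ext_{Y_{X'}}(\gamma)^{1/2}.
\]
Spectral radii are determined by characters. Hence $t^ns$ separates $X$ from $X'$ for large $t$.

\medskip
\noindent\emph{Step 2: tangent vectors.} Choose a covector $\xi$ with $\xi(v)=1$, and a point $y\in Y_X$ with trivial stabilizer in $\Lambda_X$. We have $|\Lambda_X|\leq 84(h-1)$ and $n\geq 44$, so that $n(2h-2)-|\Lambda_X|>2h-2$. By Riemann--Roch, some $q\in H^0(Y_X,K^n)$ is non-zero at $y$ and vanishes on the rest of the orbit of $y$.

Let $\Sigma$ be the image in $M$ of the orbit of $X$, with $m$ removed, and take $s$ as in Theorem \ref{thm:interpolation} (2). All the translates $\lambda s$ vanish at $X$. They do so to second order, unless the coset of $\lambda$ is represented by an element of $\Lambda_X$. Such an element is unique, since $\Lambda'$ acts freely. Therefore
\[
\tau:=\sum_{\lambda\in\Lambda/\Lambda'}\partial_v(\lambda s)=\sum_{a\in\Lambda_X}\xi(a^{-1}v)\,a_*s_0.
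\]
The symbol of $\tau$ takes the value $q(y)\neq 0$ at $y$. By Lemma \ref{lemma:small}, we have $\partial_v\tr R_s(\gamma)=c_\gamma(\tau)$, and this is non-zero for some $\gamma\in N$.
\end{proof}

\subsection{General position}

\begin{proof}[Proof of Theorem \ref{thm:A}]
As $X_0$ varies, the images of the sets $M^\circ$ form a Zariski open cover of the coarse moduli space of curves. Extract a finite subcover, and let $U_1,\ldots,U_l$ be the corresponding spaces of tensors. For $s=(s_1,\ldots,s_l)$ in $\mathcal U=\bigoplus_iU_i$, put
\[
F_s=(F_{s_1},\ldots,F_{s_l})\colon\T\longrightarrow\X(G_0),
\]
where $G_0$ is a product of general linear groups.

We now argue as in Whitney's embedding theorem. Let $Z$ be the disjoint union of the complement of the diagonal in $\T\times\T$ and of the bundle of tangent lines of $\T$. Its dimension is $6g-6$. Let $I\subset Z\times\mathcal U$ be the set of pairs $(z,s)$ such that $F_s$ fails to separate the two points, or the tangent direction, represented by $z$. It is an analytic subset. By Proposition \ref{prop:separation}, its fiber over every $z$ is a proper analytic subset of $\mathcal U$.

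Put $k=6g-5$. The $k$-fold fiber product of $I$ over $Z$ has dimension at most
\[
6g-6+k(\dim\mathcal U-1)<\dim\mathcal U^k.
\]
Its image in $\mathcal U^k$ therefore has measure zero. For $(s^1,\ldots,s^k)$ outside this image, the map
\[
F=(F_{s^1},\ldots,F_{s^k})\colon\T\longrightarrow\X(G_0^k)
\]
is an injective immersion. Its components come from algebraic families by \S\ref{subsec:map}.

For the last assertion, let $\rho_1,\rho_2,\ldots$ be the components of $F(X)$, and let $b$ be larger than all their ranks. Consider $\bigoplus_i\rho_i^{\oplus b^{i-1}}$. The multiplicity of an irreducible representation in this sum, written in base $b$, has its multiplicities in the $\rho_i$ as digits. Thus the sum determines $F(X)$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Take for the $z_i$ the pullbacks by $F$ of finitely many traces which generate the coordinate ring of $\X(G)$ over $\Q$. Mapping classes permute the trace functions, so they preserve this ring.
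\end{proof}

\section{Constraints from complete curves}\label{sec:constraints}

In this section we prove Theorem \ref{thm:B}. Let $\mathcal C\to B$ be a non-isotrivial family of smooth curves of genus $g$ over a compact Riemann surface. Such families exist for every $g\geq 3$. Let $\widetilde B\to\T$ be the classifying map from the universal cover. The monodromy group $\Gamma\subset\Mod$ is infinite, since $\T$ contains no compact complex curve.

\subsection{Anosov representations}
We use two properties of a projective Anosov representation $\rho$, for which see \cite{GW}. First, for $\gamma\neq 1$, the matrix $\rho(\gamma)$ has a unique eigenvalue of largest modulus, and this eigenvalue is simple. Second, the numbers
\[
\ell_\gamma(\rho)=\log\sr(\rho(\gamma))+\log\sr(\rho(\gamma)^{-1})
\]
satisfy $\ell_\gamma(\rho)\geq c|\gamma|-c'$. Here $|\gamma|$ is the word length of the conjugacy class, and the positive constants $c,c'$ can be chosen locally uniformly in $\rho$.

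\begin{proof}[Proof of Theorem \ref{thm:B} (1)]
Suppose that all the values of an equivariant holomorphic map are projective Anosov, and restrict the map to $\widetilde B$. By the first property, the functions $\ell_\gamma$ are harmonic. By the second, for $a$ large the series
\[
\sum_{[\gamma]\neq 1}e^{-a\ell_\gamma},
\]
taken over conjugacy classes, converges uniformly near a compact fundamental domain of $B$. Mapping classes permute its terms. It therefore defines a subharmonic function on $B$, which must be constant.

Every term is subharmonic, so every term is harmonic. Since $\Delta e^{-a\ell_\gamma}=a^2|\nabla\ell_\gamma|^2e^{-a\ell_\gamma}$, each $\ell_\gamma$ is constant on $\widetilde B$. By equivariance, at a given point the function $\gamma\mapsto\ell_\gamma$ is then $\Gamma$-invariant. By the second property, every conjugacy class has a finite $\Gamma$-orbit. A subgroup of finite index in $\Gamma$ thus fixes a finite filling system of curves. Hence $\Gamma$ is finite, a contradiction.
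\end{proof}

\subsection{The second Chern class}
By \cite[Theorem C]{EFW}, a holomorphic relative connection on a vector bundle $\mathcal V$ over $\mathcal C$ induces a holomorphic connection on the intersection line bundle $IC_2(\mathcal V)$ over $B$. The degree of this line bundle is $\int_{\mathcal C}c_2(\mathcal V)$, which must therefore vanish.

\begin{proof}[Proof of Theorem \ref{thm:B} (2)]
Taking $\mathcal V=\End\mathcal E$, we obtain $c_2(\End\mathcal E)=0$. A family of opers has a filtration by subbundles whose graded pieces are $\mathcal L\otimes K_{\mathcal C/B}^{-i}$, for a line bundle $\mathcal L$ and $0\leq i<r$. For such a bundle,
\[
c_2(\End\mathcal E)=-\frac12\sum_{i,i'=0}^{r-1}(i-i')^2\,K_{\mathcal C/B}^2.
\]
This is negative, since $K_{\mathcal C/B}^2>0$ by Arakelov's theorem \cite{Ara}. Hence $\mathcal E$ is not a family of opers.

Suppose now that $\mathcal E$ is stable on one fiber, hence on the general fiber $C$. Let $A$ be ample on $\mathcal C$. The slope along $C$ of a subsheaf of smaller positive rank is at most that of $\mathcal E$ minus $r^{-2}$, and the $A$-slopes of all subsheaves are bounded above. Thus $\mathcal E$ is slope stable for the polarization $A+kC$ when $k$ is large. By Donaldson \cite{Don}, it has a Hermite--Einstein metric. The vanishing of $c_2(\End\mathcal E)$ makes this metric projectively flat.
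\end{proof}

\end{document}
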